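\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\title[Griffiths singularities in spin glasses]{Zeros, cavity ratios and Griffiths singularities in the Edwards--Anderson spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rare strongly coupled regions are expected to make a disordered magnet non-analytic in a whole range of temperatures. These Griffiths singularities were established in 1969 for diluted ferromagnets. For spin glasses they have remained a prediction.

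We prove that they occur in the correlation functions of the Edwards--Anderson model on $\Z^d$, $d\ge2$, for every coupling law that has no atoms and has $0$ in its support, and we determine their location. Almost surely, an even correlation function is singular at exactly those inverse temperatures that are limits of complex zeros of finite systems, and these form an explicit half-line. For Gaussian couplings the correlation functions are nowhere analytic, either in the temperature or in the field.
\end{abstract}

\maketitle

\section{Introduction}

For a finite subgraph $G=(V,E)$ of $\Z^d$ with couplings $J\in\R^E$, the Ising partition function is
\[
Z_{G,J}(\beta)=\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\beta\sum_{e\in E}J_e\sigma_e\Big),
\]
where $\sigma_e=\sigma_u\sigma_v$ for $e=uv$. For a set $A$ of vertices or of edges we put $\sigma_A=\prod_{a\in A}\sigma_a$, and we write $\av{\sigma_A}_{G,J}$ for its Gibbs expectation. When all couplings equal $1$, the infinite lattice has a phase transition at an inverse temperature $\beta_c$. In the Edwards--Anderson model the couplings are independent random variables with a common law $\nu$, most often a Gaussian.

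A random sample contains arbitrarily large regions in which the couplings are strong and unfrustrated. Such regions can be ordered while the system as a whole is not. Griffiths~\cite{Gri69} showed that in a diluted ferromagnet they make the magnetization non-analytic at zero field, above the transition temperature; see also~\cite{Sut82}. His argument uses the Lee--Yang theorem, which confines the zeros in the field to a line and so prevents the contributions of different regions from cancelling.

No such theorem holds when the couplings have both signs. A Griffiths phase for spin glasses was predicted by Randeria, Sethna and Palmer~\cite{RSP85} and is supported by numerical work on the zeros~\cite{MNH08}. For Gaussian couplings the singularities are expected even at arbitrarily high temperature, see~\cite[Section 9]{GHM01} and the introduction of~\cite{BCO05}. Rigorous work has mostly gone in the other direction, proving uniqueness, decay of correlations and smoothness in spite of the rare regions~\cite{FI84,DKP95,BCO05}. A singularity in the field was exhibited in~\cite{COT82} for a one-dimensional long-range model with a specially chosen law. We know of no published proof of a Griffiths singularity in the Edwards--Anderson model.

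In this paper we prove the prediction for the correlation functions of a sample, when $\nu$ is continuous. We use no cluster expansion and no assumption on the phase of the system. Cancellation is excluded by varying one coupling at a time, and the singularities are then located by means of normal families.

\subsection{Cavity ratios}
Throughout, $d\ge2$, the law $\nu$ has no atoms, and $0\in\supp\nu$. We put
\[
K:=\sup\{|s|:s\in\supp\nu\}\in(0,\infty],\qquad \HH:=\{\beta\in\mathbb C:\operatorname{Re}\beta>0\}.
\]
A pair $(G,J)$ is \emph{admissible} if $G$ is a finite subgraph of $\Z^d$ and all $J_e$ lie in $\supp\nu$. The \emph{zero-locus} $\overline{\mathcal Z}$ is the closure in $\HH$ of
\[
\mathcal Z:=\{\beta\in\HH: Z_{G,J}(\beta)=0\text{ for some admissible }(G,J)\}.
\]
Let $G-e$ be the graph $G$ with the edge $e$ deleted and all vertices kept. The \emph{cavity ratio} of $e$ is the meromorphic function
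\[
R_{G,J,e}(\beta):=\av{\sigma_e}_{G-e,J}.
\]
The \emph{activity-locus} $\mathcal A$ consists of the points of $\HH$ at which the cavity ratios of admissible pairs do not form a normal family. These two terms are taken from de Boer, Buys, Guerini, Peters and Regts~\cite{BBGPR}, who proved that the corresponding loci coincide for the hard-core model on graphs of bounded degree.

\subsection{Main result}
Let $\mu_\beta$ denote the infinite-volume state of a sample. At low temperature it may not be unique, so we work with metastates, defined in Subsection~\ref{sub:meta}. For a finite set $A\subset\Z^d$ the \emph{singular-locus} is the random set
\[
\mathcal S_A:=\{\beta_0>0:\beta\mapsto\mu_\beta(\sigma_A)\text{ is not analytic at }\beta_0\}.
\]

\begin{main}
In every metastate, almost surely, every non-empty finite set $A\subset\Z^d$ of even size satisfies
\[
\mathcal S_A=\overline{\mathcal Z}\cap(0,\infty)=\mathcal A\cap(0,\infty)=\{\beta>0:\beta K\ge\beta_c\}.
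\]
\end{main}

For example, if the couplings are uniform on $[-1,1]$, the correlations are analytic on $(0,\beta_c)$ and at no point of $[\beta_c,\infty)$. If they are Gaussian, the correlations are nowhere analytic. This includes the high temperatures at which the state is unique and correlations decay exponentially.

The singularities also appear in a disorder average, namely the link overlap of two replicas at different temperatures.

\begin{corollary}\label{cor:overlap}
For an edge $e$ and $\beta_0>0$, the function $q(\beta,\beta')=\EE[\mu_\beta(\sigma_e)\mu_{\beta'}(\sigma_e)]$ is analytic at $(\beta_0,\beta_0)$ if and only if $\beta_0K<\beta_c$.
\end{corollary}

In Theorem~\ref{thm:field} we obtain singularities in the magnetic field as well. For Gaussian couplings, at any fixed temperature, the magnetization at a site is almost surely a nowhere analytic function of the field.

\begin{remark}
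Our results do not decide whether the disorder-averaged free energy is analytic, since averaging can remove singularities of individual samples. They also do not cover laws with atoms, for which the proof of Proposition~\ref{prop:transfer} breaks down.
\end{remark}

\begin{conjecture}
If the couplings are independent fair signs, then almost surely $\mathcal S_{\{u,v\}}=[\beta_c,\infty)$ for every edge $uv$.
\end{conjecture}

\subsection{Infinite-volume states}\label{sub:meta}
Let $Q$ be the set of positive rationals, and let $\mu=(\mu_\beta)_{\beta\in Q}$ be a family of probability measures on $\{\pm1\}^{\Z^d}$. For a finite set $S$ of edges, the \emph{cavity state} is obtained by switching off the couplings in $S$:
\[
\av{F}_S(\beta):=\frac{\mu_\beta\big(F\exp(-\beta\sum_{e\in S}J_e\sigma_e)\big)}{\mu_\beta\big(\exp(-\beta\sum_{e\in S}J_e\sigma_e)\big)},\qquad\beta\in Q.
\]
A \emph{metastate} is a random pair $(J,\mu)$, with the $J_e$ independent of law $\nu$, such that
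\begin{itemize}
\item[(M1)] the law of $(J,\mu)$ is translation invariant;
\item[(M2)] each $\mu_\beta$ is a Gibbs measure for $J$ at inverse temperature $\beta$;
\item[(M3)] for each finite $S$, the vector $J_S$ is independent of the cavity state $\av{\cdot}_S$, regarded as a function on $Q$.
\end{itemize}
This is the notion of Aizenman and Wehr~\cite{AW90}, taken jointly in $\beta$. Metastates exist: the three properties hold locally on large tori and pass to any subsequential limit in law. Whenever the Gibbs measure is unique, $\mu_\beta$ is that measure.

We call a function on $Q$ analytic at $\beta_0$ if it agrees near $\beta_0$ with a holomorphic function. Restricting to rational $\beta$ only strengthens the assertions of non-analyticity.

\medskip
\noindent{\bf Organization.}
Section~\ref{sec:prelim} contains notation and the inclusion $\mathcal A\subseteq\overline{\mathcal Z}$. In Section~\ref{sec:active} we show that every $\beta>0$ with $\beta K\ge\beta_c$ is active, and in Section~\ref{sec:free} that the correlations are analytic when $\beta K<\beta_c$. Section~\ref{sec:sing} contains the main step, that real points of the zero-locus are singular, and completes the proof of the Main Theorem. The last section treats the magnetic field.

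\section{Preliminaries}\label{sec:prelim}

\subsection{Ratios and zeros}
For $s\in\R$ put $t_s(\beta)=\tanh(\beta s)$. The zeros of $\sinh$ and $\cosh$ are imaginary, and
\[
t_s-t_{s'}=\frac{\sinh(\beta(s-s'))}{\cosh(\beta s)\cosh(\beta s')}.
\]
This gives the following facts, which we use without further comment.

\begin{lemma}\label{lem:t}
The functions $t_s$ are holomorphic on $\HH$ and omit $\pm1$. For each $\beta\in\HH$ the map $s\mapsto t_s(\beta)$ is injective. In particular $t_s$ has no zeros in $\HH$ when $s\ne0$.
\end{lemma}

The next argument is the one used in~\cite{BBGPR} for the hard-core model.

\begin{prop}\label{prop:montel}
The activity-locus is contained in the zero-locus.
\end{prop}

\begin{proof}
Let $D\subset\HH$ be a disk disjoint from $\mathcal Z$, and fix distinct non-zero $s_1,s_2\in\supp\nu$. For an admissible pair with ratio $R=R_{G,J,e}$ we have
\[
Z_{G,J}=\cosh(\beta J_e)\,Z_{G-e,J}\,(1+t_{J_e}R).
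\]
The ratio does not depend on $J_e$. Taking $J_e=s_1$ and $J_e=s_2$ shows that on $D$ it avoids $-1/t_{s_1}$ and $-1/t_{s_2}$. It also avoids $\infty$, because $Z_{G-e,J}$ has no zeros in $D$. Hence $(R+1/t_{s_1})/(1/t_{s_1}-1/t_{s_2})$ omits $0$, $1$ and $\infty$, and Montel's theorem applies.
\end{proof}

\subsection{Changing finitely many couplings}
Let $(J,\mu)$ be a metastate and $S$ a finite set of edges. For $s\in\R^S$ define the following functions on $Q$:
\begin{equation}\label{eq:W}
W_s:=\Big\langle\prod_{e\in S}(1+t_{s_e}\sigma_e)\Big\rangle_S=\sum_{T\subseteq S}\av{\sigma_T}_S\prod_{e\in T}t_{s_e},
\end{equation}
\[
\av{F}_{S,s}:=\frac1{W_s}\Big\langle F\prod_{e\in S}(1+t_{s_e}\sigma_e)\Big\rangle_S.
\]
Note that $W_s>0$ on $Q$ and that $\mu=\av{\cdot}_{S,J_S}$. If $s$ and $s'$ differ only at $e$, and $t=t_{s_e}$, $t'=t_{s'_e}$, then
\begin{equation}\label{eq:step}
\frac{W_{s'}}{W_s}=\Big\langle\frac{1+t'\sigma_e}{1+t\sigma_e}\Big\rangle_{S,s}=\frac{1-tt'+(t'-t)\av{\sigma_e}_{S,s}}{1-t^2}.
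\end{equation}
Property (M2) has the following immediate consequence.

\begin{lemma}\label{lem:free}
If $S$ contains all edges incident to a finite set $V$, then under $\av{\cdot}_S$ the spins in $V$ are independent fair signs.
\end{lemma}

Let $D\subset\HH$ be a disk centered on the real axis. We call a function on $Q$ \emph{holomorphic on $D$}, or \emph{meromorphic on $D$}, if it agrees with such a function on $Q\cap D$ outside a discrete subset of $D$. The extension is unique, and we use the same symbol for it. Both conditions are Borel: on smaller disks one can write the extension as a quotient of bounded holomorphic functions and use Montel's theorem.

\subsection{The ferromagnet}
We need two known results for couplings equal to $1$. See~\cite{Gri06} for the random-cluster representation.

\begin{lemma}[{\cite{DRT19} and \cite[Section 5.6]{Gri06}}]\label{lem:tail}
For $\beta<\beta_c$, the number of vertices in the random-cluster component of the origin in $\Z^d$ has a finite exponential moment.
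\end{lemma}

\begin{lemma}\label{lem:order}
For $\beta>\beta_c$ there are $L\ge0$ and $c>0$ with the following property. For every $N$, the free Ising model on $B_N=\{-N,\dots,N\}^2\times\{-L,\dots,L\}^{d-2}$ satisfies $\av{\sigma_x\sigma_y}\ge c$ for all $x,y\in B_N$.
\end{lemma}

\begin{proof}
By Griffiths' inequality it suffices to treat $y=0$. For $d\ge3$ this is Bodineau's theorem~\cite{Bod05}, in the form given in~\cite[Theorem 1.1]{Sev}.

For $d=2$, use duality and exponential decay under wired boundary conditions~\cite{DRT19}. They show that a $3k\times k$ rectangle at distance at least $k$ from the boundary of $B_N$ is crossed lengthwise with probability at least $1-Ce^{-c'k}$. Any $x$ can be joined to $0$ by a bounded number of edges and a chain of such rectangles, with boundedly many of each dyadic size. The FKG inequality gives the claim.
\end{proof}

\section{Activity for $\beta K\ge\beta_c$}\label{sec:active}

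We construct ratios that jump at a prescribed temperature. The graphs consist of two ordered blocks joined by many long paths, so that the blocks play the role of the two terminals in Sokal's generalized theta graphs~\cite{Sok04}.

\begin{prop}\label{prop:active}
If $\beta_0>0$ and $\beta_0K\ge\beta_c$, then $\beta_0\in\mathcal A$.
\end{prop}

\begin{proof}
As $\mathcal A$ is closed, we may assume that $\beta_0|s|>\beta_c$ for some $s\in\supp\nu$. We give all edges the coupling $s$. Flipping the spins on the even sublattice changes the signs of $s$ and of the ratio. After rescaling $\beta$ we may therefore take $s=1$.

Suppose that the ratios are normal on a disk $D$ around $\beta_0$. Choose a real $\beta_1>\beta_0$ in $D$, and let $L$ and $c$ be given by Lemma~\ref{lem:order} at $\beta_1$. For $k\ge1$ put
\[
m=2k+1,\qquad n=\lceil(\tanh\beta_0)^{-m}\rceil,\qquad N=m+n.
\]
Consider the three lattice boxes
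\[
X=[-2N,0]\times[0,2N],\qquad P=[0,2k]^2,\qquad Y=[m,m+2N]\times[0,2N],
\]
each multiplied by $[-L,L]^{d-2}$ and taken with its internal edges. In what follows, omitted coordinates are zero. Let $G_k$ be the union of
\begin{itemize}
\item the three boxes;
\item the edge $e$ from $u=(2k,0)\in P$ to $v=(m,0)\in Y$;
\item the $n$ straight paths from $a_j=(0,j)$ to $b_j=(m,j)$, for $m\le j<m+n$.
\end{itemize}

Let $\av{\cdot}_0$ be the Ising measure on the disjoint union of $X\cup P$ and $Y$. Summing over the interior spins of the paths shows that the ratio of $e$ is
\[
R_k=\frac{\big\langle\sigma_u\sigma_v\prod_j(1+\tau\sigma_{a_j}\sigma_{b_j})\big\rangle_0}{\big\langle\prod_j(1+\tau\sigma_{a_j}\sigma_{b_j})\big\rangle_0},\qquad\tau=(\tanh\beta)^m.
\]
For $0<\beta<\beta_0$ we have $n\tau\to0$ as $k\to\infty$. The products then tend to $1$ uniformly in $\sigma$. Since $\av{\sigma_u\sigma_v}_0=0$, it follows that $R_k(\beta)\to0$.

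At $\beta_1$ we have $\tau\ge1/n$ for large $k$. By Griffiths' inequalities, replacing $\tau$ by $1/n$ can only decrease $R_k$. The denominator is then at most $(1+1/n)^n<3$. All terms in the expansion of the numerator are non-negative, so it is at least
\[
\frac1n\sum_j\av{\sigma_u\sigma_{a_j}}_0\av{\sigma_v\sigma_{b_j}}_0\ge c^3.
\]
Here we used $\av{\sigma_u\sigma_{a_j}}_0\ge\av{\sigma_u\sigma_0}_P\av{\sigma_0\sigma_{a_j}}_X\ge c^2$.

A subsequential limit of the $R_k$ is thus a meromorphic function on $D$ that vanishes on an interval but not at $\beta_1$. This is impossible.
\end{proof}

\section{Analyticity for $\beta K<\beta_c$}\label{sec:free}

In this section $K<\infty$ and $0<\beta_0<\beta_c/K$. The results hold for all couplings in $[-K,K]$. We use Newman's comparison of a spin glass with a ferromagnet~\cite{New97} and turn it into a zero-free disk by induction. A general principle for deducing zero-freeness from couplings is given in~\cite{SS26}.

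Let $H$ be a finite graph, possibly with multiple edges, and put $v_e(\beta)=e^{2\beta|J_e|}-1$. Call a set $\omega$ of edges \emph{unfrustrated} if each of its cycles contains an even number of negative couplings. Let $k(\omega)$ be its number of components, counting isolated vertices. Expanding $e^{\beta J_e\sigma_e}=e^{-\beta|J_e|}(1+v_e\mathbf 1_{J_e\sigma_e>0})$ gives
\begin{equation}\label{eq:FK}
e^{\beta\sum_e|J_e|}Z_{H,J}(\beta)=\sum_{\omega\text{ unfrustrated}}2^{k(\omega)}\prod_{e\in\omega}v_e(\beta).
\end{equation}
Let $\phi_{H,J}$ be the probability measure proportional to these weights at $\beta_0$. Given $\omega$, the spins on each component take one of the two configurations that satisfy its edges, independently and uniformly. We write $\phi_{H,K}$ when all couplings equal $K$.

\begin{lemma}\label{lem:coupling}
Let $U\subseteq V(H)$, and let $J$ and $J'$ agree on all edges not incident to $U$. There is a coupling of $\omega\sim\phi_{H,J}$, $\omega'\sim\phi_{H,J'}$ and $\bar\omega\sim\phi_{H,K}$ with the following properties, where $C$ is the union of the components of $\bar\omega$ that meet $U$.
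\begin{enumerate}
\item Neither $\omega$ nor $\omega'$ contains an edge between $C$ and its complement.
\item Given $C$ and the states of the edges incident to $C$, the configurations $\omega$ and $\omega'$ coincide on $H-C$ and have law $\phi_{H-C,J}$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
Given all other edges, an edge $e$ is open under $\phi_{H,J}$ with probability $v_e/(v_e+2)$ if its ends are not connected, and with probability $v_e/(v_e+1)$ or $0$ if they are. This is at most the corresponding probability under $\phi_{H,K}$, given any larger configuration. The configurations of positive weight are closed under deleting edges, so the heat-bath dynamics is irreducible. Holley's coupling therefore shows that $\phi_{H,J}(\cdot\mid\xi)$ is stochastically dominated by $\phi_{H,K}(\cdot\mid\bar\xi)$ whenever $\xi\le\bar\xi$ are feasible configurations on a common set of edges. The same holds for $J'$.

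Explore $C$ from $U$ one edge at a time, using the same uniform random variable for the three configurations. On the revealed edges $\omega$ and $\omega'$ stay below $\bar\omega$, which gives (1). The weights in~\eqref{eq:FK} then factor over $C$ and $H-C$. So the remaining parts of $\omega$ and $\omega'$ have the same law $\phi_{H-C,J}$, and we take them equal.
\end{proof}

\begin{prop}\label{prop:zerofree}
There is a disk $D$ around $\beta_0$ on which $Z_{H,J}$ has no zeros, for every finite subgraph $H$ of $\Z^d$ and all couplings in $[-K,K]$. For each finite set $T$ of edges, the functions $\av{\sigma_T}_{H,J}$ with $T\subseteq E(H)$ are uniformly bounded on $D$.
\end{prop}

\begin{proof}
Let $X$ be the size of the union of the components of two neighboring vertices in the random-cluster model on $\Z^d$ at $\beta_0K$. By Lemma~\ref{lem:tail}, $\EE e^{\kappa X}<\infty$ for some $\kappa>0$. Choose $\varepsilon\in(0,1)$ with $(1-\varepsilon)^{-2d}\le e^{\kappa/2}$. By dominated convergence there is a $\delta>0$ with
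\begin{equation}\label{eq:delta}
2\,\EE\big[\big((1+\delta)^{dX}-1\big)e^{\kappa X/2}\big]\le\varepsilon.
\end{equation}
Put $w_e=v_e(\beta)/v_e(\beta_0)$, with $w_e=1$ if $J_e=0$. Choose $D$ with closure in $\HH$ such that $|w_e-1|\le\delta$ for $\beta\in D$ and $|J_e|\le K$.

Fix $\beta\in D$. Let $\Phi(H)$ be the expectation of $\prod_{e\in\omega}w_e$ under $\phi_{H,J}$. It is the quotient of the values of~\eqref{eq:FK} at $\beta$ and at $\beta_0$. We prove by induction on the number of edges that
\begin{equation}\label{eq:ind}
\Phi(H)\ne0\qquad\text{and}\qquad|\Phi(H)/\Phi(H-e)-1|\le\varepsilon\quad\text{for all }e\in E(H).
\end{equation}
Without edges, $\Phi(H)=1$. Otherwise apply Lemma~\ref{lem:coupling}, with $U$ the two ends of $e$ and with $J'$ obtained by setting $J_e$ to zero. Let $\alpha$ and $\alpha'$ be the products of the $w_f$ over the edges of $\omega$ and of $\omega'$ inside $C$. Then
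\[
\Phi(H)-\Phi(H-e)=\EE\big[(\alpha-\alpha')\,\Phi(H-C)\big].
\]
There are at most $d|C|$ edges inside $C$, so $|\alpha-\alpha'|\le2((1+\delta)^{d|C|}-1)$. The graph $H-C$ arises from $H-e$ by deleting at most $2d|C|$ edges and some isolated vertices. By induction,
\[
|\Phi(H-C)|\le(1-\varepsilon)^{-2d|C|}\,|\Phi(H-e)|.
\]
As $|C|$ is stochastically dominated by $X$, the bound~\eqref{eq:delta} gives~\eqref{eq:ind}. This proves the first assertion.

By~\eqref{eq:ind}, the quotient $Z_{H,J'}/Z_{H,J}$ is bounded on $D$ in terms of $|T|$ whenever $J$ and $J'$ differ only on $T$. Since $\sinh(2\beta K)\ne0$, we can write $\sigma_ee^{\beta J_e\sigma_e}$ as a linear combination of $e^{\beta K\sigma_e}$ and $e^{-\beta K\sigma_e}$, with coefficients bounded on $D$. Hence $\av{\sigma_T}_{H,J}$ is a bounded combination of $2^{|T|}$ such quotients.
\end{proof}

\begin{corollary}\label{cor:analytic}
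Let $A$ be a finite set of vertices of even size, and let the couplings lie in $[-K,K]$. For $\beta K<\beta_c$ the expectation of $\sigma_A$ is the same in all Gibbs measures. It extends to a holomorphic function on a disk around $\beta_0$, with a radius and a bound that do not depend on $J$.
\end{corollary}

\begin{proof}
Take a box $\Lambda\supset A$ with a boundary condition $\eta$. Merge the exterior vertices into one vertex $w$, giving a boundary edge $xy$ with $y\notin\Lambda$ the coupling $J_{xy}\eta_y$. Since $|A|$ is even, this does not change the expectation of $\sigma_A$. Setting the couplings at $w$ to zero gives the free boundary condition.

Apply Lemma~\ref{lem:coupling} with $U=\{w\}$, at any real $\beta<\beta_c/K$. The two expectations differ by at most twice the probability that $C$ meets $A$. This tends to zero as $\Lambda\uparrow\Z^d$, because $\beta K<\beta_c$. So the free expectations converge, and their limit is the expectation in every Gibbs measure.

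Finally, $\sigma_A=\sigma_T$ for a finite set $T$ of edges, obtained by pairing the points of $A$ with paths. Proposition~\ref{prop:zerofree} and Vitali's theorem complete the proof.
\end{proof}

\section{Zeros imply singularities}\label{sec:sing}

Fix a metastate, a non-empty finite set $A\subset\Z^d$ of even size, and a disk $D\subset\HH$ centered on the real axis.

\begin{theorem}\label{thm:sing}
If $D$ meets $\mathcal Z$, then almost surely $\mu(\sigma_A)$ is not holomorphic on $D$.
\end{theorem}

Consider the event
\[
\mathcal H:=\{\mu(\sigma_e)\text{ is holomorphic on }D\text{ for every edge }e\text{ of }\Z^d\}.
\]
We first show that a continuation of the single function $\mu(\sigma_A)$ forces $\mathcal H$. We then show that $\mathcal H$ has probability zero. The theorem follows at once from these two statements, Propositions~\ref{prop:transfer} and~\ref{prop:null}.

\subsection{From one correlation to all edges}
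For an edge $e$ put
\[
a=\av{\sigma_A}_{\{e\}},\qquad R=\av{\sigma_e}_{\{e\}},\qquad\psi=\av{\sigma_A\sigma_e}_{\{e\}}-aR.
\]

\begin{lemma}\label{lem:cov}
Almost surely, $\psi(\beta)\neq0$ for all $\beta\in Q$.
\end{lemma}

\begin{proof}
Fix $\beta\in Q$, and let $\Lambda$ be a cube containing $A$ and $e=uv$. As $\Lambda$ is $2$-connected, its vertices can be ordered from $u$ to $v$ so that all initial and all final segments are connected~\cite{LEC67}. Cut this order just after the first element of $A$. We get a partition of $\Lambda$ into connected sets $U\ni u$ and $U'\ni v$ with $|A\cap U|=1$.

Let $S$ be the set of edges incident to $\Lambda$, and condition on $\av{\cdot}_S$. Define polynomials in the variables $x_f$, $f\in S\setminus\{e\}$, by
\[
N(F)=\Big\langle F\prod_{f\in S\setminus\{e\}}(1+x_f\sigma_f)\Big\rangle_S,\qquad P=N(\sigma_A\sigma_e)N(1)-N(\sigma_A)N(\sigma_e).
\]
Then $\psi(\beta)$ is the value of $P/N(1)^2$ at $x_f=t_{J_f}(\beta)$.

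Now put $x_f=1$ for the edges inside $U$ or inside $U'$, and $x_f=0$ for the others. By Lemma~\ref{lem:free}, under $N/N(1)$ the spins on $U$ and on $U'$ are constant, with independent fair values $\xi$ and $\xi'$. Both $\sigma_A$ and $\sigma_e$ equal $\xi\xi'$, so $P/N(1)^2=1$ at this point. Hence $P$ is not the zero polynomial. By (M3) the variables $t_{J_f}(\beta)$ are conditionally independent and have no atoms, so almost surely $P$ does not vanish at them.
\end{proof}

The next proof is in the spirit of spectral averaging for random operators~\cite{SW86}. A pole created at $e$ moves with $J_e$, while the points at which it could cancel do not.

\begin{prop}\label{prop:transfer}
Almost surely, if $\mu(\sigma_A)$ is holomorphic on $D$, then $\mathcal H$ occurs.
\end{prop}

\begin{proof}
Fix an edge $e$ and condition on $\av{\cdot}_{\{e\}}$. By Lemma~\ref{lem:cov} we may assume that $\psi$ has no zeros on $Q$. With coupling $s$ on $e$, the two correlations are
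\begin{equation}\label{eq:mobius}
g_s:=\av{\sigma_A}_{\{e\},s}=a+\frac{t_s\psi}{1+t_sR},\qquad r_s:=\av{\sigma_e}_{\{e\},s}=\frac{t_s+R}{1+t_sR}.
\end{equation}
Let $\Sigma$ be the set of $s\in\R$ for which $g_s$ is holomorphic on $D$. We claim that $r_s$ is holomorphic on $D$ for all but countably many $s\in\Sigma$. This suffices, because $J_e$ has no atoms and is independent of the cavity state, and there are countably many edges.

We may assume that $\Sigma$ contains distinct points $s_1,s_2,s_3$. Write $g_i$ and $t_i$ for the corresponding functions. On $Q$ we have
\begin{equation}\label{eq:diff}
g_i-g_j=\frac{(t_i-t_j)\,\psi}{(1+t_iR)(1+t_jR)},
\end{equation}
which is nowhere zero for $i\ne j$. Therefore
\[
M:=\frac{(g_1-g_2)(t_1-t_3)}{(g_1-g_3)(t_1-t_2)}=\frac{1+t_3R}{1+t_2R}
\]
is meromorphic on $D$. The function $t_3-t_2M=(t_3-t_2)/(1+t_2R)$ has no zeros on $Q$, so $R=(M-1)/(t_3-t_2M)$ is meromorphic on $D$ as well. By~\eqref{eq:diff} and~\eqref{eq:mobius}, so are $\psi$ and $a$, and $\psi$ is not identically zero.

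Let $\mathcal N\subset D$ be the countable set formed by the zeros of $\psi$ and the poles of $a$, $R$ and $\psi$. It does not depend on $s$. Suppose that $s\in\Sigma\setminus\{0\}$ and that $1+t_sR$ vanishes at $\zeta\in D$. Then $\zeta\in\mathcal N$, since otherwise $g_s$ would have a pole at $\zeta$. Moreover $\zeta$ determines $s$, through $t_s(\zeta)=-1/R(\zeta)$.

So for all but countably many $s\in\Sigma$, we have $s\neq0$ and the function $1+t_sR$ has no zeros in $D$. For these $s$,
\[
r_s=\frac1{t_s}+\frac{t_s-1/t_s}{1+t_sR}
\]
is holomorphic on $D$.
\end{proof}

\subsection{Almost isolated clusters}
We will plant a graph with a zero in $D$ and couple it weakly to the rest of the sample. To do so we need a consequence of $\mathcal H$ that involves only the cavity state.

\begin{lemma}\label{lem:mero}
Let $S$ be a finite set of edges. Almost surely on $\mathcal H$, the functions $\av{\sigma_T}_S$, $T\subseteq S$, are meromorphic on $D$.
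\end{lemma}

\begin{proof}
Condition on $\av{\cdot}_S$. Let $\Sigma$ be the set of $s\in\R^S$ such that $\av{\sigma_e}_{S,s}$ is holomorphic on $D$ for all $e\in S$. On $\mathcal H$ we have $J_S\in\Sigma$, so by (M3) we may assume that $\nu^S(\Sigma)>0$.

Sample $x$ and $y$ independently from $\nu^S$. By repeated use of the Cauchy--Schwarz inequality, the set $B=\prod_{e\in S}\{x_e,y_e\}$ lies in $\Sigma$ with probability at least $\nu^S(\Sigma)^{2^{|S|}}$. As $\nu$ has no atoms, we can fix such a set $B\subseteq\Sigma$ with $x_e\ne y_e$ for all $e$.

Changing one coordinate at a time in~\eqref{eq:step} shows that $W_s/W_x$ is holomorphic on $D$ for every $s\in B$. The equations~\eqref{eq:W} for $s\in B$ form a linear system for the $\av{\sigma_T}_S$, with matrix
\[
\bigotimes_{e\in S}\begin{pmatrix}1&t_{x_e}\\1&t_{y_e}\end{pmatrix}.
\]
This matrix has a holomorphic inverse on $\HH$. Hence each $\av{\sigma_T}_S/W_x$ is holomorphic on $D$. Taking $T=\emptyset$ shows that $1/W_x$ is holomorphic, and the lemma follows by division.
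\end{proof}

\begin{prop}\label{prop:null}
If $D$ meets $\mathcal Z$, then $\PP(\mathcal H)=0$.
\end{prop}

\begin{proof}
Among the admissible pairs whose partition function has a zero in $D$, choose $(G,J^*)$ with the fewest edges. Let $\zeta\in D$ be such a zero and $e$ an edge of $G$. Then $Z_{G-e,J^*}$ has no zeros in $D$. Let $S$ be the set of edges of $\Z^d$ incident to $V(G)$, and extend $J^*$ by zero to $S$. Since $0\in\supp\nu$, the sets
\[
B_\eta=\{s\in\R^S:\|s-J^*\|_\infty<\eta\},\qquad\eta>0,
\]
have positive $\nu^S$-measure.

For $s\in\R^S$, let $s^\circ$ be $s$ with its $e$-coordinate replaced by $0$. By Lemma~\ref{lem:free},
\begin{equation}\label{eq:planted}
W_{J^*}=\frac{Z_{G,J^*}}{2^{|V(G)|}\prod_{f\in E(G)}\cosh(\beta J^*_f)},
\end{equation}
and $W_{(J^*)^\circ}$ is given by the same formula for $G-e$. So $W_{J^*}/W_{(J^*)^\circ}$ is holomorphic on $D$ and vanishes at $\zeta$.

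Fix a cavity state for which all $\av{\sigma_T}_S$ are meromorphic on $D$. Choose a small circle $\Gamma$ around $\zeta$ that avoids their poles and the zeros of $W_{J^*}$. By~\eqref{eq:W}, as $s\to J^*$ the functions $W_s/W_{s^\circ}$ converge uniformly on $\Gamma$ to $W_{J^*}/W_{(J^*)^\circ}$. By the argument principle, for $s$ close to $J^*$ the function $W_s/W_{s^\circ}$ has more zeros than poles inside $\Gamma$. Its reciprocal therefore has a pole in $D$. By~\eqref{eq:step} that reciprocal equals
\[
\frac{1-t_{s_e}\av{\sigma_e}_{S,s}}{1-t_{s_e}^2},
\]
so $\av{\sigma_e}_{S,s}$ is not holomorphic on $D$. This holds for all $s\in B_\eta$ once $\eta$ is small enough, depending on the cavity state. Lemma~\ref{lem:mero}, property (M3) and dominated convergence now give
\[
\lim_{\eta\to0}\PP(\mathcal H\mid J_S\in B_\eta)=0.
\]

On the other hand, $\mathcal H$ is translation invariant. By (M1), so is $\PP(\mathcal H\mid J)$ as a function of $J$. Since $J$ is ergodic, this function is constant. Hence $\PP(\mathcal H\mid J_S\in B_\eta)=\PP(\mathcal H)$ for every $\eta$, and $\PP(\mathcal H)=0$.
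\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of the Main Theorem]
Apply Theorem~\ref{thm:sing} to all sets $A$ and all disks with rational center and radius that meet $\mathcal Z$. If $\mu(\sigma_A)$ were analytic at a real point of $\overline{\mathcal Z}$, it would be holomorphic on one of these disks. So, with $I=\{\beta>0:\beta K\ge\beta_c\}$, we have almost surely
\[
I\subseteq\mathcal A\cap(0,\infty)\subseteq\overline{\mathcal Z}\cap(0,\infty)\subseteq\mathcal S_A\subseteq I.
\]
The first inclusion is Proposition~\ref{prop:active}, the second is Proposition~\ref{prop:montel}, and the last is Corollary~\ref{cor:analytic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:overlap}]
For $\beta_0K<\beta_c$, analyticity follows from the uniform bounds in Corollary~\ref{cor:analytic}.

Conversely, put $g(\beta)=\mu_\beta(\sigma_e)$, and suppose that
\[
q(\beta,\beta')=\sum_{k,l}q_{kl}(\beta-\beta_0)^k(\beta'-\beta_0)^l
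\]
near $(\beta_0,\beta_0)$, with $|q_{kl}|\le Cr^{-k-l}$. Inner products in $L^2(\PP)$ of divided differences of $g$ are divided differences of $q$. So, as the rational nodes tend to $\beta_0$, the $k$-th divided differences of $g$ converge in $L^2(\PP)$ to a limit $g_k$, and
\[
\EE[g_kg_l]=q_{kl},\qquad\EE[g_k\,g(\beta)]=\sum_lq_{kl}(\beta-\beta_0)^l.
\]
Expanding the square shows that $g(\beta)=\sum_kg_k(\beta-\beta_0)^k$ in $L^2(\PP)$ for rational $\beta$ near $\beta_0$. Since $\|g_k\|_2\le\sqrt C\,r^{-k}$, this series almost surely has radius of convergence at least $r$. Thus $g$ is almost surely analytic at $\beta_0$, and the Main Theorem gives $\beta_0K<\beta_c$.
\end{proof}

\section{Singularities in the magnetic field}\label{sec:field}

We now fix $\beta>0$ and multiply the weight of each configuration by $\exp(h\sum_x\sigma_x)$. Metastates $(\mu_h)_{h\in Q}$ are defined and constructed as before, with $Q=\mathbb Q\setminus\{0\}$.

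\begin{theorem}\label{thm:field}
In every metastate, almost surely, the following holds for every non-empty finite set $A\subset\Z^d$.
\begin{enumerate}
\item If $\beta s\ge\beta_c$ for some $s\in\supp\nu$, then $h\mapsto\mu_h(\sigma_A)$ is not analytic at $h=0$.
\item If $\supp\nu=\R$, then $h\mapsto\mu_h(\sigma_A)$ is analytic at no point of $\R$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first check that Theorem~\ref{thm:sing} holds in the variable $h$. Replace $\HH$ by the strip $|\operatorname{Im}h|<\pi/2$, where $\cosh h\neq0$, and let $\mathcal Z$ be the set of zeros in $h$ of admissible pairs in this strip. The $t_s$ are now constants, and they satisfy Lemma~\ref{lem:t}. In Lemma~\ref{lem:free} the spins are independent with mean $\tanh h$. This affects Section~\ref{sec:sing} in two places.

First, the factor $2^{|V(G)|}$ in~\eqref{eq:planted} becomes $(2\cosh h)^{|V(G)|}$. It has no zeros in the strip, so the minimal graph $G$ still has an edge and the proof of Proposition~\ref{prop:null} is unchanged.

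Second, consider Lemma~\ref{lem:cov}, where we interchange $u$ and $v$ if $A=\{v\}$. The signs $\xi$ and $\xi'$ now have means $m=\tanh(h|U|)$ and $m'=\tanh(h|U'|)$. The covariance of $\sigma_A$ and $\sigma_e=\xi\xi'$ is $1-(mm')^2$ if $|A|$ is even, and $m'(1-m^2)$ if $|A|$ is odd. Both are non-zero for $h\in Q$.

It remains to show that the points in the statement lie in $\overline{\mathcal Z}$.

For (1), give all edges of a box $\Lambda$ the coupling $s$. Suppose that a fixed disk around $0$ contains no zeros for any $\Lambda$. On this disk the functions $|\Lambda|^{-1}\log Z_\Lambda$ are holomorphic, their real parts are uniformly bounded above, and their values at $0$ are bounded. By the Borel--Carath\'eodory inequality their second derivatives at $0$ are bounded. These derivatives equal $|\Lambda|^{-1}\sum_{x,y}\av{\sigma_x\sigma_y}_\Lambda$, which is unbounded because the susceptibility is infinite for $\beta s\ge\beta_c$~\cite{Sim80}.

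For (2), fix $h_0\in\R$ and take a path with $2n$ vertices. Give the middle edge the coupling $-b$, where $e^{2\beta b}=\cosh(2nh_0)$, and give the other edges the coupling $p$. As $p\to\infty$, the partition function divided by $2e^{\beta p(2n-2)}$ converges locally uniformly to
\[
e^{-\beta b}\cosh(2nh)+e^{\beta b}.
\]
This function vanishes at $h_0+i\pi/(2n)$. Hurwitz's theorem, followed by letting $n\to\infty$, shows that $h_0\in\overline{\mathcal Z}$.
\end{proof}

\begin{thebibliography}{BBGPR}

\bibitem[AW90]{AW90} M. Aizenman and J. Wehr, \emph{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. 130 (1990), 489--528.

\bibitem[BBGPR]{BBGPR} D. de Boer, P. Buys, L. Guerini, H. Peters and G. Regts, \emph{Zeros, chaotic ratios and the computational complexity of approximating the independence polynomial}, arXiv:2104.11615.

\bibitem[BCO05]{BCO05} L. Bertini, E. N. M. Cirillo and E. Olivieri, \emph{Graded cluster expansion for lattice systems}, Comm. Math. Phys. 258 (2005), 405--443.

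\bibitem[Bod05]{Bod05} T. Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Related Fields 132 (2005), 83--118.

\bibitem[COT82]{COT82} M. Cassandro, E. Olivieri and B. Tirozzi, \emph{Infinite differentiability for one-dimensional spin system with long range random interaction}, Comm. Math. Phys. 87 (1982), 229--252.

\bibitem[DKP95]{DKP95} H. von Dreifus, A. Klein and J. F. Perez, \emph{Taming Griffiths' singularities: infinite differentiability of quenched correlation functions}, Comm. Math. Phys. 170 (1995), 21--39.

\bibitem[DRT19]{DRT19} H. Duminil-Copin, A. Raoufi and V. Tassion, \emph{Sharp phase transition for random-cluster and Potts models via decision trees}, Ann. of Math. 189 (2019), 75--99.

\bibitem[FI84]{FI84} J. Fr\"ohlich and J. Z. Imbrie, \emph{Improved perturbation expansion for disordered systems: beating Griffiths singularities}, Comm. Math. Phys. 96 (1984), 145--180.

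\bibitem[GHM01]{GHM01} H.-O. Georgii, O. H\"aggstr\"om and C. Maes, \emph{The random geometry of equilibrium phases}, in Phase Transitions and Critical Phenomena, vol. 18, Academic Press, 2001, 1--142.

\bibitem[Gri69]{Gri69} R. B. Griffiths, \emph{Nonanalytic behavior above the critical point in a random Ising ferromagnet}, Phys. Rev. Lett. 23 (1969), 17--19.

\bibitem[Gri06]{Gri06} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem[LEC67]{LEC67} A. Lempel, S. Even and I. Cederbaum, \emph{An algorithm for planarity testing of graphs}, in Theory of Graphs (Rome, 1966), Gordon and Breach, 1967, 215--232.

\bibitem[MNH08]{MNH08} Y. Matsuda, H. Nishimori and K. Hukushima, \emph{Distribution of Lee--Yang zeros and Griffiths singularities in the $\pm J$ model of spin glasses}, arXiv:0712.4063.

\bibitem[New97]{New97} C. M. Newman, \emph{Topics in Disordered Systems}, Birkh\"auser, 1997.

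\bibitem[RSP85]{RSP85} M. Randeria, J. P. Sethna and R. G. Palmer, \emph{Low-frequency relaxation in Ising spin-glasses}, Phys. Rev. Lett. 54 (1985), 1321--1324.

\bibitem[Sev23]{Sev} F. Severo, \emph{Slab percolation for the Ising model revisited}, arXiv:2312.06831.

\bibitem[Sim80]{Sim80} B. Simon, \emph{Correlation inequalities and the decay of correlations in ferromagnets}, Comm. Math. Phys. 77 (1980), 111--126.

\bibitem[Sok04]{Sok04} A. D. Sokal, \emph{Chromatic roots are dense in the whole complex plane}, Combin. Probab. Comput. 13 (2004), 221--261.

\bibitem[SS26]{SS26} S. Shao and K. Shi, \emph{Coupling independence implies zero-freeness}, arXiv:2610.12456.

\bibitem[S\"ut82]{Sut82} A. S\"ut\H{o}, \emph{Weak singularity and absence of metastability in random Ising ferromagnets}, J. Phys. A 15 (1982), L749--L752.

\bibitem[SW86]{SW86} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

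\end{thebibliography}

\end{document}
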